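\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\P{{\mathbb P}}\def\E{{\mathbb E}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}
\def\ve{\varepsilon}\def\wh{\widehat}\def\dd{\mathrm{d}}\def\1{\mathbf{1}}
\def\A{\mathcal{A}}\def\DD{\mathcal{D}}\def\HH{\mathcal{H}}\def\RR{\mathcal{R}}
\def\rem{\noindent{\bf Remark. }}

\title{The spatial Markov property characterizes Brownian disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When a ball centered at a boundary point is removed from a Brownian disk or from the Brownian half-plane, the pieces that touch the boundary are again Brownian, and they are independent given their perimeters. We prove a converse. Consider a self-similar family of random metric disks, indexed by a perimeter $z\in(0,\infty]$, which is invariant under re-rooting along the boundary and has this Markov property. Assume that boundary length is determined by the metric, and that hull perimeters in the half-plane have finite variance. Then, up to the unit of distance, the family consists of the free Brownian disks and the Brownian half-plane. The value of the scaling exponent is part of the conclusion, and nothing is assumed about volume or about the structure of geodesics.
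\end{abstract}

\section{Introduction}

Brownian disks are the scaling limits of random planar maps with a boundary \cite{Bet,BM}, and the Brownian half-plane \cite{BMR,GM} is their limit when the perimeter is large. Le Gall \cite{LG19} constructed Brownian disks from a labeled tree in which labels are distances to the boundary. He deduced that the connected components of the complement of a ball in the Brownian map are independent Brownian disks, given their perimeters and volumes. Le Gall and Riera \cite{LGR1,LGR2,LGR3} then obtained Markov properties of the same kind in the disk and in the half-plane. These are the basis for peeling explorations in the continuum, see also \cite{MR}.

For discrete maps, the Markov property is known to be very restrictive: Angel and Ray \cite{AR} showed that the simple half-planar triangulations that are translation invariant and Markovian form a one-parameter family. The purpose of the present work is to prove a rigidity theorem of this type for random metric spaces. It describes Brownian disks without any reference to planar maps, labeled trees or the Gaussian free field.

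We need a few definitions. A \emph{disk} of perimeter $z\in(0,\infty)$ is a compact length space $(X,d)$ homeomorphic to the closed unit disk, given with a homeomorphism $\beta:\R/z\Z\to\partial X$. We require that the distance between two interior points is the infimum of the lengths of interior paths joining them. A disk of perimeter $\infty$, or \emph{half-plane}, is a proper length space homeomorphic to $\R\times\R_+$, given with a homeomorphism $\beta:\R\to\partial X$. The \emph{boundary length} is the image of Lebesgue measure under $\beta$. We use the Gromov--Hausdorff topology together with uniform convergence of $\beta$, in its local version when $z=\infty$ (see \cite{GM}).

Let $B$ be the closed ball of radius $t>0$ centered at $\beta(0)$. A \emph{gap} is a connected component of $\{u:\beta(u)\notin B\}$. When $z=\infty$, the two unbounded components count as one gap. Each gap $G$ lies in a component $U_G$ of $X\setminus B$, and distinct gaps give distinct components. We write $\wh U_G$ for the completion of $U_G$ with respect to its intrinsic metric.

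Let $(\P_z)_{0<z\le\infty}$ be probability measures, where $\P_z$ is carried by disks of perimeter $z$. We consider the following assumptions.

\begin{itemize}
\item[(H1)] \emph{Invariance.} Each $\P_z$ is invariant under the shifts $\beta\mapsto\beta(u+\cdot)$. There is a $\theta\in(0,1)$ such that, for every $\lambda>0$, the law of $(X,\lambda^\theta d,\beta(\cdot/\lambda))$ under $\P_z$ is $\P_{\lambda z}$.

\item[(H2)] \emph{Length is determined by the metric.} There is a measurable set $\DD$ of disks, of full measure under every $\P_z$, such that every isometry between two elements of $\DD$ preserves boundary length.

\item[(H3)] \emph{Markov property.} For all $z$ and $t$, $\P_z$ a.s., each $\wh U_G$ is a disk with interior $U_G\setminus\partial X$, for a parametrization that extends $\beta|_G$ (up to a translation on one of the two half-lines if $G$ is unbounded). The rest of its boundary is called the \emph{new boundary}, and has length $Y_G\in(0,\infty)$. The collection of the pairs $(G,Y_G)$ is called the \emph{record} at radius $t$. Conditionally on the records at radii $s\le t$ and on the metric ball of radius $t/3$ (with its boundary curve), the disks $\wh U_G$ are independent, with respective laws $\P_{|G|+Y_G}$.

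\item[(H4)] \emph{Moment condition.} Under $\P_\infty$, if $G$ is the unbounded gap at radius $1$, then $Y_G$ has a finite moment of order $1+\theta$. This holds in particular if it has finite variance.
\end{itemize}

Let $\P^*_z$ be the law of the free Brownian disk with perimeter $z$, and let $\P^*_\infty$ be the law of the Brownian half-plane. Known results show that this family satisfies (H1)--(H4) with $\theta=1/2$ (Section \ref{sec:B}).

\begin{theorem}\label{main}
Suppose that $(\P_z)_{0<z\le\infty}$ satisfies {\rm(H1)--(H4)}. Then $\theta=1/2$, and there is a constant $C>0$ such that, for every $z\in(0,\infty]$, the law of $(X,Cd,\beta)$ under $\P_z$ is $\P^*_z$.
\end{theorem}

In particular, the assumptions force the Hausdorff dimension to be $4$. Condition (H4) plays the role of the finite variance assumption that singles out the Gaussian law among stable laws. We expect, but do not prove, that without it there are other solutions, related to the maps with large vertex degrees of \cite{BC,BBCK}.

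The closest earlier result is the axiomatic characterization of the Brownian map by Miller and Sheffield \cite{MS}. They work with measured metric spheres. Besides a Markov property for filled balls, they assume invariance under resampling of the marked points, and conditional independence of the slices that geodesics cut out of a filled ball. The slice assumption is what makes the boundary length a branching process. We make neither of these two assumptions, and we only remove balls centered on the boundary.

Let us outline the proof. The first half determines the law of the record. By removing two balls in the two possible orders, we find that explorations under $\P_z$ and $\P_\infty$ are related by a weight of the form (perimeter)$^{-a}$, as in the peeling of random maps \cite{Bud,CLG}. We then compute the rate at which two boundary arcs come into contact when one of them grows. This rate can be computed from either side of the contact, which gives $a=2+\theta$. Conservation of probability, which is a continuous form of Tutte's equation, then yields
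$$\frac{\Gamma(1-a)^2}{\Gamma(2-2a)}=0,$$
hence $a=5/2$.

The second half recovers the metric from the lengths. We peel the unknown disk and a Brownian disk by thin layers, with identical records. Thanks to the construction of \cite{LG19}, this produces a $1$-Lipschitz map from the Brownian disk onto the unknown one. To show that it is an isometry, we use repeatedly that two ordered random variables with the same law are equal, as in the re-rooting argument of \cite[Section 8]{LG13}.

Section \ref{sec:prel} contains preliminaries. Section \ref{sec:abs} relates disks to the half-plane, and Section \ref{sec:len} identifies the law of the record. The coupling is built in Section \ref{sec:coup}, and the proof of Theorem \ref{main} is completed in Section \ref{sec:id}.

\section{Preliminaries}\label{sec:prel}

\subsection{Removing the neighborhood of an arc}

An \emph{arc} is a compact interval of parameters, possibly a point but never the whole circle. We identify it with its image under $\beta$. For an arc $I$, set $B(I,t)=\{x:d(x,I)\le t\}$, and define gaps, components and records as before. If $\wh U$ is a disk as in (H3), then
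\begin{equation}\label{flow}
d(x,I)=t+d_{\wh U}(x,\hbox{new boundary}),\qquad x\in U.
\end{equation}
Indeed, a geodesic from $x$ to $I$ stays in $U$ until it reaches the new boundary. Hence, going from radius $t$ to radius $t+s$ amounts to removing from $\wh U$ the $s$-neighborhood of its new boundary. By (H2), the boundary length of a component does not depend on the succession of removals that produced it.

Suppose that $I=[0,y]$. Given a gap $G$, we write $G=(y+R,z-L)$ and
$$Y=Y_G,\qquad \Delta=Y-y-L-R,$$
so that $\wh U_G$ has perimeter $z+\Delta$. In the half-plane, this notation always refers to the unbounded gap $\R\setminus[-L,y+R]$. In a compact disk, for $y+l+r<z$, we write $\{L<l,R<r\}$ for the event $\{d(I,[y+r,z-l])>t\}$. On this event, the notation refers to the gap containing $[y+r,z-l]$.

For a compact disk $V$, we write $h_V$, or $h$, for the distance to $\partial V$, and we call it the height. We set $V^\eta=\{h_V\ge\eta\}$. The \emph{inradius} of $V$ is $\max h_V$.

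\subsection{Known facts about Brownian disks}\label{sec:B}

Let $\HH$ and $\HH^\partial$ be the Hausdorff measures with gauges $r^4\log\log(1/r)$ and $r^2\log\log(1/r)$. With suitable normalizations, the following holds under $\P^*_z$, for $z<\infty$.

\begin{itemize}
\item[(B1)] The distance between two interior points is the infimum of the lengths of interior paths made of finitely many segments of geodesics to the boundary \cite[Theorem 1]{LG19}.

\item[(B2)] There are at most three geodesics from any point to the boundary, and only one if the point lies in the relative interior of such a geodesic. This is proved in \cite{LG10} for geodesics to the root of the Brownian map. It passes to the disks embedded in the Brownian map in \cite{LG19}, whose boundaries are at constant distance from the root.

\item[(B3)] For fixed $r>0$, a.s., the intrinsic metric of each component of $\{h>r\}$ extends continuously to a metric on its closure \cite{LGR1}.

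\item[(B4)] The volume measure is $\HH$ \cite{LG22}, and the boundary length is the restriction of $\HH^\partial$ to the boundary \cite{MD}. The mean volume is $z^2$ \cite{LG19}.

\item[(B5)] We have $\E^*_z[\HH(h<\ve)]\le Cz\ve^2$. For $\HH$-a.e.\ $x$, the component of $x$ in $\{h>r\}$ shrinks to $x$ as $r\uparrow h(x)$.
\end{itemize}

Both parts of (B5) follow from the re-rooting formula for $\mathbb N^*_0$ in \cite[Section 5]{LG19}. In the notation of that section, it gives
$$\mathbb N^*_0\Big((1-e^{-\mathcal Z^*_0})\,\HH(h<\ve)\Big)=2\int_0^\ve\Big(1-(1+x\sqrt{2/3})^{-3}\Big)\dd x=O(\ve^2),$$
and scaling yields the first part. The same formula shows that, seen from a typical point, labels along the tree start like a Brownian motion. They thus go below their initial value immediately, which yields the second part.

Let us check our assumptions for the Brownian family. Property (H1) is standard, and (H2) follows from (B4). Le Gall and Riera \cite{LGR2} prove that the component of $X\setminus B$ containing a given boundary point is, given its perimeter, a free Brownian disk independent of its complement (the hull). They prove in \cite{LGR3} the corresponding statement for the unbounded component of the half-plane, and they show that its new boundary has an exponentially distributed length. By (B4), the hull determines the earlier records, and it contains the other components. Finally, a fixed neighborhood of $\beta(0)$ in a large Brownian disk is close in total variation to the one in the half-plane \cite{BMR,GM}. This transfers to the half-plane the description of boundary length and the law of the bounded components. So (H3) and (H4) hold.

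In particular, everything that we prove about $(\P_z)$ also applies to $(\P^*_z)$.

\subsection{Two approximation lemmas}

From now on, we assume (H1)--(H4). Say that a sequence of random compact disks is \emph{tame} if their laws are bounded by a fixed constant times mixtures of the $\P_z$, and if their perimeters are tight in $(0,\infty)$. By scaling, the second condition may be replaced by tightness of the inradii in $(0,\infty)$. A tame sequence $(V_n)$ is tight, and its limits in law are carried by $\DD$. Moreover, given $\ve>0$, the set $V_n^\eta$ is $\ve$-dense in $V_n$ with probability close to $1$ when $\eta$ is small, uniformly in $n$.

\begin{lemma}\label{closure}
Let $X$ be a random compact disk. Let $U_1\subset U_2\subset\cdots$ be connected open subsets, each meeting $\partial X$ along an interval that contains a fixed point $x$, and let $U$ be their union. Suppose that $\wh U_n$ is a disk with interior $U_n\setminus\partial X$, for a parametrization extending $\beta$, and that $(\wh U_n)$ is tame. Then $\wh U$ is a disk in the same way, and $\wh U_n$, rooted at $x$, converges in probability to $\wh U$. In particular the perimeters converge.
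\end{lemma}

\proof The set $U^\eta=\{d(\cdot,\partial X\cup U^c)\ge\eta\}$ is compact, contains $\wh U_n^\eta$, and is contained in $U_n$ for large $n$. On compact subsets of $U$, the intrinsic metrics $d_{U_n}$ decrease to $d_U$, uniformly by Dini's theorem. With high probability when $\eta$ is small, $U^\eta$ is $\ve$-dense in $\wh U_n$. Since $d_U\le d_{U_n}$, the same holds in $\wh U$. So $\wh U_n\to\wh U$ in probability as metric spaces.

By tameness, along any subsequence we may further assume that the pair consisting of $X$ and the parametrized disk $\wh U_n$ converges in law. The limit equips $\wh U$ with the structure of a disk in $\DD$, whose parametrization extends $\beta$. On $U$, its height function is $\lim h_{\wh U_n}=d(\cdot,\partial X\cup U^c)$, so that its interior is $U\setminus\partial X$. By (H2), there is only one such parametrization. The limit is thus a function of $X$ that does not depend on the subsequence, and the convergence holds in probability. \endproof

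\begin{lemma}\label{stab}
Let $(V_n)$ and $(V'_n)$ be tame, and let $\delta_n\to0$. Let $A_n$ be a boundary arc of $V_n$ whose parameter distance from the root is bounded below in probability. Suppose that $V'_n$ is the completion of a connected open set $U_n\subset V_n$, that its interior is $U_n\setminus\partial V_n$, and that $U_n$ contains the component of the root in $V_n\setminus B(A_n,\delta_n)$. Then the difference of the perimeters of $V_n$ and $V'_n$ tends to $0$ in probability.
\end{lemma}

\proof The complement of a boundary arc in a disk is connected. By tameness, for each $\eta>0$, we thus have $V_n^\eta\subset U_n$ with probability tending to $1$. Since $V_n^\eta$ contains $(V'_n)^\eta$, it is $\ve$-dense in both disks with high probability when $\eta$ is small. On this set, $d_{V'_n}$ lies between $d_{V_n}$ and the intrinsic metric of $V_n^{\eta'}$, for any fixed $\eta'<\eta$. When $\eta'$ is small these two bounds are uniformly close with high probability, by our definition of a disk and Dini's theorem. Every limit in law of $(V_n,V'_n)$ is therefore a pair of isometric elements of $\DD$, and (H2) applies. \endproof

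\section{From the half-plane to the disks}\label{sec:abs}

\subsection{Existence of bounded gaps}

We argue under $\P_\infty$. For $y\in[0,\infty]$, set $R^y_t=\sup\{u:d([-y,0],u)\le t\}$, and let $R_t=R^0_t$. Cutting a half-line into arcs of length $y\in(0,\infty)$ gives
\begin{equation}\label{union}
\P_\infty(R^\infty_t>x)\le\sum_{k\ge0}\P_\infty(R^y_t>x+ky).
\end{equation}

\begin{lemma}\label{heavy}
We have $\E_\infty[R_1^{1+\theta}]=\infty$. Consequently, for the ball $B(0,1)$ and every $\ve>0$, we have $\P_\infty(Y<\ve R)>0$.
\end{lemma}

\proof By (H3) and \eqref{flow}, given the past, $R_{t+1}-R_t$ has the law of $R_1^y$ with $y=Y_t$. If the moment were finite, $R^y_1$ would thus have a finite moment of order $1+\theta$ for some $y>0$. By \eqref{union}, $R^\infty_1$ would have a finite moment of order $\theta$. Now $R_n$ is stochastically dominated by a sum of $n$ independent copies of $R^\infty_1$, which is $o(n^{1/\theta})$ by the Marcinkiewicz law of large numbers. This contradicts the fact that $R_n$ has the law of $n^{1/\theta}R_1$. The second assertion follows from (H4). \endproof

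\begin{lemma}\label{pocket}
With positive probability, $B(0,1)$ has a bounded gap.
\end{lemma}

\proof Suppose not. By (H1), a.s.\ for every $u$, the function $d(u,\cdot)$ is monotone on each side of $u$. Then $R^y=R$ for all $y$, so that $R$ has stationary independent increments. It is a stable subordinator of index $\theta<1$, and thus it has jumps. Hence there are $0<p<q$ such that $d(0,\cdot)$ is constant on $[p,q]$ with positive probability.

Fix $p<u<v<q$, remove $B(u,s)$, and use on the unbounded component $\wh U$ the parametrization that extends $\beta$ on the left. If $s$ is small, with positive probability $0$ and $v$ belong to $U$, and both $v$ and the new boundary have parameters in $[p,q]$. By (H3), it then happens with positive probability that $d_{\wh U}(0,\cdot)$ equals a constant $m$ on $[p,q]$. In that case $d(0,u)=m+s$ and $d(0,v)\le m$, contradicting monotonicity. \endproof

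\subsection{An absolute continuity relation}

\begin{proposition}\label{abs}
There is a constant $a\ge1$ such that the following holds for $0<s<t$ and almost every $z>0$. Let $F\ge0$ be a measurable function of the triples $(L,R,Y)$ for $B(0,s)$ and $B(0,t)$, and of the metric ball of radius $t/3$. Then, for $l+r<z$,
\begin{equation}\label{abs1}
\E_z[F;\,L<l,R<r]=\E_\infty\big[F\,(1+\Delta/z)^{-a};\,L<l,R<r\big],
\end{equation}
where $L,R,\Delta$ refer to the radius $t$.
\end{proposition}

\proof \emph{Step 1.} Reversing all parametrizations if necessary, we may assume that $B(0,1)$ has bounded gaps in $\R_+$ with positive probability. Write such a gap as $(\alpha,\alpha+\ell)$, and let $e$ be the length of its new boundary. Let $\mu\ne0$ be the intensity measure of the triples $(\alpha,\ell,e)$ under $\P_\infty$.

Fix $k>0$, and consider the event where $k$ lies in a bounded gap of $B(0,1)$ and $B(k,t)\cap B(0,1)=\varnothing$. We evaluate $F$ for the balls centered at $k$, and we remove the two balls in either order. The component lying between them is the same in both cases, so that the two new arcs of its boundary have the same lengths, by (H2). The same applies with $s$ in place of $t$. If $B(k,t)$ is removed first, the gap of $B(0,1)$ is $(\alpha,\alpha+\ell+\Delta)$ in the new coordinates. Hence (H3) gives, for every $g\ge0$,
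\begin{multline}\label{comm}
\int\mu(\dd\alpha\,\dd\ell\,\dd e)\,g(\alpha,e,\ell+e)\,\E_{\ell+e}[F;\,L<k-\alpha,\ R<\alpha+\ell-k]\\
=\E_\infty\Big[F\int\mu(\dd\alpha\,\dd\ell\,\dd e)\,g(\alpha,e,\ell+e-\Delta)\,\1_{\{\alpha<k-L,\ k-L+Y<\alpha+\ell\}}\Big].
\end{multline}

Choose $M$ such that $\mu(\alpha\le M,e\le M)>0$, and set
$$W(\dd z)=\mu(\alpha\le M,\ e\le M,\ \ell+e\in\dd z).$$
At most one gap contributes to $W((2M,\infty))$, so this quantity is at most $1$. Moreover, $W$ has unbounded support. Indeed, by Lemma \ref{heavy} and scaling, we can choose $t$ so that, with positive probability, $Y$ is as small and $-\Delta$ is as large as we wish. For a suitable $k$, the right-hand side of \eqref{comm} is then positive when $F=1$ and $g(\alpha,e,z)=\1_{\{\alpha\le M,e\le M,z>x\}}$, for any given $x$.

\emph{Step 2.} Let $F$ vanish outside $\{L<l,R<r\}$, and take $k=M+l$. If $g$ is a function of $z$ supported on $(l+r+2M,\infty)$, multiplied by $\1_{\{\alpha\le M,e\le M\}}$, the constraints in \eqref{comm} hold automatically. We get
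$$\int W(\dd z)\,g(z)\,\E_z[F]=\E_\infty\Big[F\int W(\dd z)\,g(z-\Delta)\Big].$$
By scaling, the same identity holds for the image of $W$ under $z\mapsto\lambda z$, for every $\lambda\le1$. Integrating with respect to $\dd\lambda/\lambda$ replaces $W$ by the measure with density $w(z)=W((z,\infty))/z>0$. Using scaling once more, we obtain that, for every $\lambda>0$ and a.e.\ $z>l+r+2M/\lambda$,
\begin{equation}\label{ratio}
\E_z[F]=\E_\infty\Big[F\,\frac{w(\lambda(z+\Delta))}{w(\lambda z)}\Big].
\end{equation}
The left-hand side does not involve $\lambda$. So, for a.e.\ $z>l+r$ and a.s.\ on $\{L<l,R<r\}$, the ratio in \eqref{ratio} takes the same value for all large rational $\lambda$, hence for all large $\lambda$ by right-continuity. Since $\Delta$ is not a.s.\ zero, $w(\rho x)/w(x)$ has a positive finite limit as $x\to\infty$ for a set of values of $\rho$ of positive measure. By Karamata's characterization theorem \cite[Theorem 1.4.1]{BGT}, the limit is $\rho^{-a}$ for every $\rho>0$, with some real $a$. We have $a\ge1$ because $w(z)\le1/z$ for $z>2M$. \endproof

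\subsection{The Markov property for arcs}

\begin{proposition}\label{arcs}
{\rm(i)} Let $z<\infty$, let $I$ be an arc and let $t>0$. The components associated with the gaps of $B(I,t)$ are disks as in {\rm(H3)}. Given the record, they are independent with laws $\P_{|G|+Y_G}$.

{\rm(ii)} There are probability measures $K_t(y;\cdot)$ on triples $(\Delta,L,R)$, for $y\ge0$ and $t>0$, such that, if $I=[0,y]$ and $y+l+r<z$,
\begin{equation}\label{abs2}
\E_z[f(\Delta,L,R);\,L<l,R<r]=K_t\big(y;\,f\,(1+\Delta/z)^{-a}\,\1_{\{L<l,R<r\}}\big).
\end{equation}
They are the transition kernels of a self-similar Markov process $(Y,L,R)$, in which $L$ and $R$ are additive components. Started from $0$, this process has the finite-dimensional marginals of the one associated with the balls $B(0,t)$ under $\P_\infty$. For every $y$, the law of $(L,R)$ under $K_t(y;\cdot)$ is its law for $B([0,y],t)$ under $\P_\infty$. Finally, $K_t(y;\cdot)\to K_t(0;\cdot)$ as $y\downarrow0$, and $K_t(1;Y^{1+\theta})<\infty$ for some $t$.
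\end{proposition}

\proof Apply (H3) at the radii $s$ and $s+t$. By \eqref{flow} and (H2), inside a component at radius $s$, the record at radius $s+t$ is a function of this component and of its new boundary. Hence (i) holds for almost every value taken by the pair (perimeter, length of the new boundary) at radius $s$. In the half-plane, the conditional law of the increments between $s$ and $s+t$ is a kernel $K^\circ_t(Y_s;\cdot)$.

Now use Proposition \ref{abs} and Fubini's theorem. For a.e.\ $y$ with respect to the law of $Y_s$ under $\P_\infty$, and for a.e.\ $z>y$, both (i) and \eqref{abs2} hold with $K^\circ_t$ in place of $K_t$. Moreover $K^\circ_t(y;Y^{1+\theta})<\infty$ by (H4). Since $Y_s$ has the law of $s^{1/\theta}Y_1$, the values of $y$ obtained as $s$ varies are dense.

Given any $(z,y,t)$, choose such triples $(z_n,y_n,t_n)\to(z,y,t)$, with $y_n/z_n$ and $t_n/z_n^\theta$ decreasing. After rescaling to perimeter $z$, the component of a given boundary point increases to its component in $X\setminus B(I,t)$. The inradii of these components increase and are bounded by the diameter of $X$, so Lemma \ref{closure} applies. Independence passes to the limit, and we get (i).

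The same approximation, applied to two values of $z$ simultaneously, shows that \eqref{abs2} defines a measure $K_t(y;\cdot)$ that does not depend on $(z,l,r)$. It is the vague limit of $K^\circ_{t_n}(y_n;\cdot)$, and it coincides with $K^\circ_t(y;\cdot)$ for the dense set of values of $y$ found above. Scaling and the semigroup property follow from (H1), (i) and \eqref{flow}. The total mass of $K_t(1;\cdot)$ is thus at most $1$ and nonincreasing in $t$. It equals $1$ for a dense set of times, hence for all times. So vague limits are weak limits. This gives the assertion about $(L,R)$, and another application of Lemma \ref{closure} gives the convergence as $y\downarrow0$. \endproof

\begin{lemma}\label{cont}
Let $I$ be an arc of positive length in a disk of law $\P_z$, $z<\infty$. Let $x\notin I$ be a boundary point, and let $t\ge0$ satisfy $\P_z(d(I,x)=t)=0$. Then the gap of $x$ in $B(I,t)$ and the length of its new boundary are continuous in probability at $(I,x,t)$. For $t=0$, the new boundary is $I$ by convention.
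\end{lemma}

\proof Let $(I_n,x_n,t_n)\to(I,x,t)$. If $t=0$, apply Lemma \ref{stab} with $V_n=X$. If $t>0$, let $\ve_n\to0$ slowly enough that, with probability tending to $1$,
$$B(I,t-\ve_n)\subset B(I_n,t_n)\subset B(I,t+\ve_n).$$
On the event $\{d(I,x)>t\}$, let $V_n$ be the component of $x$ for $B(I,t-\ve_n)$, and let $A_n$ be its new boundary. Lemma \ref{stab}, with $\delta_n=2\ve_n$, applies to the components of $x$ for both $B(I_n,t_n)$ and $B(I,t)$. By tameness, $B(A_n,\delta_n)$ meets $\partial V_n$ only at parameters close to $A_n$, so the endpoints of the gaps also converge. \endproof

\section{The evolution of boundary lengths}\label{sec:len}

\subsection{The generator}

\begin{lemma}\label{feller}
The process $(Y,L,R)$ is a Feller process on $[0,\infty)^3$.
\end{lemma}

\proof We first check that, for all $M,\eta>0$,
\begin{equation}\label{unif}
\sup_{y\le M}K_\ve(y;\,|Y-y|+L+R>\eta)\longrightarrow0\qquad\hbox{as }\ve\to0.
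\end{equation}
By Lemma \ref{cont}, \eqref{abs2} and scaling, this holds if $y$ is restricted to $[y_0,M]$, with $y_0>0$. As $L$ and $R$ are stochastically monotone in $y$, it remains to bound $K_\ve(y;Y>\eta)$ for small $y$. Choose $t_0$ so small that $K_{t_0}(0;Y\ge\eta/2)$ is small and that $K_s(y';Y>\eta/2)\ge1/2$ for all $y'\ge\eta$ and $s\le t_0$. Then $K_\ve(y;Y>\eta)\le2K_{t_0}(y;Y>\eta/2)$, which is small for small $y$. This proves \eqref{unif}.

The same argument with $\eta$ large shows that the laws $K_s(1;\cdot)$, $s\le t$, are tight. So $K_t(1;\cdot)$ is continuous in $t$. Scaling gives continuity in $y>0$ and the required behavior at infinity. Continuity at $y=0$ is part of Proposition \ref{arcs}. \endproof

Start from $Y=1$ and perform Lamperti's time change \cite{Lam}, up to the first time when $Y$ or its left limit vanishes. By self-similarity, this gives a L\'evy process, possibly killed, in the group with product $(y,l,r)(y',l',r')=(yy',l+yl',r+yr')$. By Hunt's formula \cite{Hunt}, and since $L$ and $R$ are nondecreasing, the generator at the starting point acts on functions of $(\Delta,L,R)$ by
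$$\A f=\Big(\frac{\sigma^2}2\partial^2_\Delta+b\,\partial_\Delta+b_L\partial_L+b_R\partial_R\Big)f(0)+\int\big(f-f(0)-\Delta\1_{\{|\Delta|\le1\}}\partial_\Delta f(0)\big)\,\dd\Pi.$$
Here $b_L,b_R\ge0$, the measure $\Pi$ integrates $1\wedge(\Delta^2+L+R)$, and killing corresponds to jumps to $\{Y=0\}$. We have
\begin{equation}\label{gen}
\lim_{t\to0}t^{-1}\big(K_t(1;f)-f(0)\big)=\A f
\end{equation}
whenever $f$ is bounded, smooth near $0$ and $\Pi$-a.e.\ continuous. The jump measure $\Pi_y$ from $Y=y$ is $y^{-\theta}$ times the image of $\Pi$ under multiplication by $y$.

After a jump to a large value $y'$, the process $Y$ stays above $y'/2$ for a given time with probability at least $1/2$. The last assertion of Proposition \ref{arcs} therefore implies
\begin{equation}\label{mom}
\int_{\{Y>2\}}Y^{1+\theta}\,\dd\Pi<\infty.
\end{equation}

\subsection{Contacts between boundary arcs}

\begin{lemma}\label{double}
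Let $z<\infty$ and let $I,J,J'$ be pairwise disjoint arcs. Then
$$\P_z\big(d(I,J)\le t,\ d(I,J')\le t\big)=o(t)\qquad\hbox{as }t\to0.$$
\end{lemma}

\proof Suppose that this probability is at least $\eta t_n$ along a sequence $t_n\to0$. Say that three disjoint arcs on a circle of length $z'\in(z/2,2z)$ are \emph{admissible} if, after rescaling to length $z$ and rotating, their interiors contain $I,J,J'$ respectively. This is an open condition. For admissible arcs, the probability that the first is within distance $2t_n$ of both others is at least $\eta t_n$.

Fix admissible arcs $I_1,I_2,I_3$. By Lemma \ref{cont}, there is a $\tau>0$ with the following property: for each $s\le\tau$, with probability at least $1/2$, the arcs $I_2,I_3$ lie in the same gap of $B(I_1,s)$, and form an admissible triple with its new boundary. Apply the Markov property at the times $s=2jt_n\le\tau$. The events where both $d(I_1,I_2)$ and $d(I_1,I_3)$ belong to $(s,s+2t_n]$ are disjoint, and each has probability at least $\eta t_n/2$. Summing over $j$ and letting $n\to\infty$, we get that, for every admissible triple,
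$$\P\big(d(I_1,I_2)=d(I_1,I_3)\big)>0.$$

Now remove $B(I_2,s)$ instead. For every small $s$, with positive probability, $I_1$, the new boundary and $I_3$ are admissible in a component $\wh U$. So, with positive probability, the last two arcs are at the same distance $m$ from $I_1$ in $\wh U$. In that case $d(I_1,I_2)=m+s$. We also have $d(I_1,I_3)=m$, since a path from $I_1$ that leaves $U$ has length at least $m$. Every small $s>0$ is thus an atom of the law of $d(I_1,I_2)-d(I_1,I_3)$, which is absurd. \endproof

\begin{proposition}\label{contact}
We have $a=2+\theta$. There is a constant $c>0$ such that, for $z<\infty$ and disjoint arcs $I,J$,
$$\lim_{t\to0}\frac1t\,\P_z(d(I,J)\le t)=\Lambda_z(I\times J),\qquad \Lambda_z(\dd u\,\dd v)=\frac{c\,z^a}{s^a(z-s)^a}\,\dd u\,\dd v,$$
where $s\in(0,z)$ is $v-u$ modulo $z$. Furthermore, the restriction of $\Pi$ to $\{R>0\}$ is the image of $c\,s^{-a}\1_{\{0<u<1<u+s\}}\dd u\,\dd s$ under $(u,s)\mapsto(\Delta,L,R)=(-s,0,u+s-1)$. The symmetric statement holds on $\{L>0\}$.
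\end{proposition}

\proof Take $I=[0,1]$ and $J=[1+r,z-l]$, and set $f_{z,l,r}=(z+\Delta)^{-a}\1_{\{L<l,R<r\}}$. By \eqref{abs2} and \eqref{gen}, if $l$ and $r$ avoid a countable set,
\begin{equation}\label{kill}
\lim_{t\to0}t^{-1}\P_z(d(I,J)\le t)=-z^a\A f_{z,l,r}.
\end{equation}
For arbitrary disjoint arcs, let $\kappa(I,J)$ be the limit of the left-hand side along an ultrafilter. By \eqref{kill}, scaling and monotonicity, it is finite. It is symmetric and rotation invariant. In each variable it is subadditive, and superadditive on disjoint arcs by Lemma \ref{double}. Superadditivity, applied to many rotated copies of $J$, gives $\kappa(I,J)\le C|J|$ locally. Hence $\kappa$ is additive and continuous, so that $\kappa(I,J)=\Lambda_z(I\times J)$ for a measure $\Lambda_z$. By \eqref{kill} this measure does not depend on the ultrafilter, so the limit exists. In the coordinates $(u,s)$ we have $\Lambda_z=\dd u\,\lambda_z(\dd s)$, where $\lambda_z$ is invariant under $s\mapsto z-s$.

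Subtract \eqref{kill} for two values of $r$, and rescale. For $A\subset(0,z-y-l)$, we get
\begin{equation}\label{diff}
\Lambda_z\big([0,y]\times(y+A)\big)=\int(1+\Delta/z)^{-a}\,\1_{\{L<l,\,R\in A\}}\,\dd\Pi_y.
\end{equation}
The left-hand side does not depend on $l$, so $\Pi(L>0,R>0)=0$. As $z\to\infty$, it converges to $\Pi_y(R\in A)$. Thus $\Lambda_z$ converges vaguely to a translation invariant measure $\dd u\,\lambda_\infty(\dd s)$, and scaling forces $\lambda_\infty(\dd s)=c\,s^{-2-\theta}\dd s$ with $c\ge0$.

Next divide \eqref{diff} by $y$ and let $y\to0$. We have $\Delta=Y-y-R$ on $\{R>0\}$, and $\Pi_y(Y>\ve)=y^{-\theta}\Pi(Y>\ve/y)=o(y)$ by \eqref{mom}. It follows that
\begin{equation}\label{lam}
\lambda_z(\dd s)=c\,(1-s/z)^{-a}s^{-2-\theta}\,\dd s.
\end{equation}

Suppose that $c=0$. Then $\P_\infty(R^M_\delta>\ve)=o(\delta)$ for all finite $M$ and $\ve>0$. Consider the balls $B(0,j\delta)$, $j\le1/\delta$, under $\P_\infty$. The corresponding values of $Y$ are all bounded by $M$ with high probability when $M$ is large. A union bound then shows that $t\mapsto R_t$ has no jumps, and the same holds for $L$. This contradicts Lemma \ref{pocket}. So $c>0$, and the symmetry of \eqref{lam} gives $a=2+\theta$.

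Finally, for a compact set $A\subset(0,\infty)$, formulas \eqref{diff} and \eqref{lam} give $\int(z+\Delta)^{-a}\1_{\{R\in A\}}\dd\Pi$ for all large $z$. Since
\begin{equation}\label{stielt}
(z+\Delta)^{-a}=\Gamma(a)^{-1}\int_0^\infty q^{a-1}e^{-qz}e^{-q\Delta}\,\dd q,
\end{equation}
these integrals determine the distribution of $\Delta$ on $\{R\in A\}$. They agree with those of the measure in the statement. \endproof

\subsection{Identification of the generator}

Set
$$\A^\circ f=c\int_0^1\dd u\int_0^\infty\frac{\dd s}{s^a}\Big(f(-s,0,(u+s-1)^+)+f(-s,(s-u)^+,0)-2f(0)+2s\,\partial_\Delta f(0)\Big).$$
This operator describes the following dynamics. Each point $u$ of the growing arc is glued at rate $c\,s^{-a}\dd s$ to the points at distance $s$ on either side, and the total length is compensated.

\begin{proposition}\label{identgen}
We have $a=5/2$, $\theta=1/2$ and $\A=\A^\circ$. The kernels $K_t$ are determined by $c$.
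\end{proposition}

\proof Fix $u$, and put $p=1-u+r$ and $p'=u+l$. The Hadamard finite part of the integral of a pure power over $(0,\infty)$ is zero. So, for $f=f_{z,l,r}$, the inner integral in $\A^\circ f$ is the finite part of
$$\Big(\int_0^p+\int_0^{p'}\Big)\frac{\dd s}{s^a(z-s)^a}.$$
By analytic continuation of Euler's beta integral, this equals
$$b_a\,z^{1-2a}-\int_p^{z-p'}\frac{\dd s}{s^a(z-s)^a},\qquad\hbox{where } b_a=\frac{\Gamma(1-a)^2}{\Gamma(2-2a)}.$$
Integrate over $u$, and compare with \eqref{kill} and Proposition \ref{contact}. We obtain
$$(\A-\A^\circ)f_{z,l,r}=-c\,b_a\,z^{1-2a}.$$
The jumps with $L+R>0$ are the same for both operators, and $|\Delta|$ is integrable on them. After removing them, we are left with two L\'evy generators $\A_0$ and $\A_0^\circ$ in the variable $\Delta$, with jumps in $[-1,\infty)$, such that
\begin{equation}\label{tutte}
(\A_0-\A_0^\circ)\big[(1+\Delta/z)^{-a}\big]=-c\,b_a\,z^{-1-\theta},\qquad z>1.
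\end{equation}
For $z\ge2$, we have $|(1+\Delta/z)^{-a}-1+a\Delta/z|\le C\min(\Delta^2/z^2,|\Delta|/z)$. By \eqref{mom} and dominated convergence, the left-hand side of \eqref{tutte} is thus $b'/z+o(z^{-1-\theta})$ as $z\to\infty$, for some constant $b'$. Hence $b_a=0$. Since $2<a<3$, this means that $a=5/2$.

Now \eqref{tutte} and \eqref{stielt} show that $\A_0$ and $\A_0^\circ$ have the same Laplace exponent. Therefore $\A f=\A^\circ f+(b_L\partial_L+b_R\partial_R)f(0)$. A computation with beta integrals gives, for $q>0$,
$$\A[Y^q]=2c\,\Gamma(-3/2)\,\frac{q\,\Gamma(q+1)}{\Gamma(q+1/2)}+q\,(b_L+b_R).$$
This is the Laplace exponent of the L\'evy process associated with $Y$ by Lamperti's transformation. It vanishes at $0$ with a positive derivative, so that $Y$ never reaches $0$ and the kernels are determined by $\A$.

It remains to see that $b_L=b_R=0$. The drift of $Y+L+R$ is at most $CY^{1/2}$, so that $\E_\infty[R^1_1]<\infty$. By \eqref{union}, $R^\infty_1$ is finite. Since $R^1_t\le R^\infty_t$, and $R^\infty_t$ has the law of $t^2R^\infty_1$, we have $R^1_t/t\to0$ in probability. So $b_R=0$, and similarly $b_L=0$. \endproof

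Multiplying distances by a constant, \emph{we assume from now on that $c$ takes the same value for $(\P_z)$ and $(\P^*_z)$}.

\subsection{The joint law of the gaps}

\begin{proposition}\label{record}
For $z<\infty$, every arc $I$ and every $t>0$, the record of $B(I,t)$ has the same law under $\P_z$ and under $\P_z^*$.
\end{proposition}

\proof By Lemma \ref{closure}, the record is continuous in probability along decreasing sequences of arcs and radii. We may thus assume that $|I|>0$, and replace $t$ by an independent exponential variable $T$ with arbitrary parameter $q$. We prove by induction on $k$ that the part of the record concerning the gaps of $k$ boundary points $x_1<\cdots<x_k$ outside $I$ has the same law in both families. Gaps are open, so it is enough to do this for almost every choice of the points. The case $k=1$ follows from \eqref{abs2} and Proposition \ref{identgen}.

Let $k\ge2$, $J=[x_1,x_k]$ and $\tau=d(I,J)$. On $\{\tau>T\}$ there is only one gap to consider. For $s<\tau$, let $\xi_s$ be the state at time $s$, which consists of the gap containing $J$ and of the length of its new boundary. Given a state $\xi$, a point $u$ of its new boundary and $v\in J$, let $\xi^{u,v}$ be the pair of states obtained by identifying $u$ and $v$, all lengths being preserved. Each of them contains fewer than $k$ of our points.

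Let $0\le\Phi\le1$ be a continuous function of the data of the $k$ points. Let $\Psi$ be the expected value of $\Phi$ at time $T$ when we start from such a pair of states, in two independent disks. By induction, $\Psi$ is the same for both families. By Lemma \ref{cont}, which applies for all but countably many $t$, $\Psi$ is continuous. We claim that
\begin{equation}\label{split}
\E_z[\Phi;\,\tau\le T]=\int_0^\infty e^{-qs}\,\E_z\Big[\1_{\{\tau>s\}}\int\Lambda(\dd u\,\dd v)\,\Psi(\xi_s^{u,v})\Big]\dd s,
\end{equation}
where $\Lambda$ is the contact measure of the current disk, restricted to the product of the new boundary and $J$. This will complete the induction.

We first describe one short step. Let $(z_n,I_n)\to(z,I)$ and $\delta_n\to0$. Let $I'$ be a short arc in the interior of $I$, let $J'$ be a short arc between two consecutive points $x_i$, and let $E_n=\{d(I',J')\le\delta_n\}$. This event has probability $(\Lambda_z(I'\times J')+o(1))\delta_n$. By Lemma \ref{double}, conditionally on $E_n$ and with probability tending to $1$, the set $B(I',\delta_n)$ meets the boundary only near $I'\cup J'$, and $B(I_n,\delta_n)$ meets it only near $I\cup J'$.

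Let $V_n$ and $V'_n$ be the components of $x_i$ for these two sets. By \eqref{abs2}, \eqref{gen} and the form of $\Pi$, the perimeter of $V_n$ is within $|I'|+|J'|+o(1)$ of the length obtained by identifying a point of $I'$ with a point of $J'$. Both sequences are tame given $E_n$. For $V'_n$, this is because $E_n$ is contained in $\{d(I_n,J')\le\delta_n\}$, which has comparable probability and is determined by the record of $B(I_n,\delta_n)$. By Lemma \ref{stab}, $V'_n$ has the same perimeter as $V_n$ up to $o(1)$.

Now let $I'$ and $J'$ range over families of disjoint short arcs that almost cover $I$ and $J$. The events $E_n$ are disjoint up to probability $o(\delta_n)$, by Lemma \ref{double}. Apply the Markov property at the times $j\delta_n$, sum over $j$, and use Fatou's lemma. This gives the inequality $\ge$ in \eqref{split}.

For $\Phi=1$ there is equality. Indeed, $L$ and $R$ are pure jump processes, so the closures of their ranges are Lebesgue null. For almost all $(l,r)$, the process therefore leaves $\{L<l,R<r\}$ by a jump from inside this set. Dynkin's formula for $f_{z,l,r}$, with \eqref{abs2} and \eqref{kill}, then gives \eqref{split} for $\Phi=1$. Applying the inequality to $\Phi$ and to $1-\Phi$ proves the claim. \endproof

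The record determines which boundary points belong to $B(I,t)$. In particular,
\begin{equation}\label{bdlaw}
d(\beta(u),\beta(v))\hbox{ has the same law under }\P_z\hbox{ and }\P^*_z,\hbox{ for all }u,v.
\end{equation}

\section{A coupling with the Brownian disk}\label{sec:coup}

Starred symbols refer to the Brownian disk. A \emph{matched pair} of perimeter $z$ is a coupling of $X$ and $X^*$, of laws $\P_z$ and $\P^*_z$, with a bijection $\pi:X^*\to X$ such that, a.s.,
$$\pi\circ\beta^*=\beta,\qquad d(\pi x,\pi y)\le d^*(x,y)\le3\,d(\pi x,\pi y),\qquad \HH(\pi A)=\varkappa\,\HH(A)$$
for all points $x,y$ and Borel sets $A$ of $X^*$. Here $\varkappa=\E_1[\HH(X)]$. This section is devoted to the following statement.

\begin{proposition}\label{match}
Matched pairs exist, and $0<\varkappa<\infty$.
\end{proposition}

\subsection{Peeling by layers}

Fix a small $\ve>0$. A \emph{round} in a disk $V$ depends on parameters $N,m,\zeta$, and goes as follows.
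\begin{enumerate}
\item Cut $\partial V$ into $N\ge3$ arcs $I_1,\dots,I_N$ of equal lengths, and give color $i$ to $I_i$. Choose independent delays $s_i$, uniform on $(0,\ve^2)$, and set $\delta=\ve/m$. Initially, $V$ is the only \emph{hole}.
\item Perform $m$ sweeps. In the $k$-th sweep, consider successively the colors $i$ such that $s_i\le(k-1)\delta$. In each hole where color $i$ is present, remove the $\delta$-neighborhood of the arc of this color. The components whose gap contains a change of color become holes, and their new boundaries get color $i$. The rest of the former hole is called a \emph{cell}.
\item At the end, holes of perimeter at most $\zeta$ are also declared to be cells. The other holes are the \emph{children} of $V$.
\end{enumerate}
Each color occupies at most one arc in each hole. The sum over holes of the number of colors minus $2$ does not increase, so there are never more than $N$ holes. By Proposition \ref{arcs}, given all the records, the current holes are independent disks from the same family as $V$.

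\begin{lemma}\label{round}
Given $z$ and $p>0$, we can choose $N,\zeta,m$ so that the following holds with probability at least $1-p$, under both $\P_z$ and $\P^*_z$. The arcs $I_i$ and the cells of step 3 have diameter at most $\ve^2$, and the children of $V$ lie in $\{h_V\ge\ve-3\ve^2\}$.
\end{lemma}

\proof The first two properties hold if $N$ is large and then $\zeta$ is small. Set $f_i=s_i+d(\cdot,I_i)$. We claim that a point $x$ such that $f_i(x)<\ve-3\delta$, and $f_j(x)>f_i(x)+3\delta$ for all $j\ne i$, ends up in a cell.

Let $g$ be a geodesic from $I_i$ to $x$. Then $f_j>f_i+3\delta$ along $g$. We show by induction that, if $x$ is in a hole after $k$ sweeps, then a terminal segment of $g$, on which $f_i\ge(k-1)\delta$, joins the arc of color $i$ to $x$ in this hole. During the next sweep, the neighborhoods removed by a color $j\neq i$ lie in $\{f_j\le(k+1)\delta\}$, so they miss this segment. If color $i$ is not active, then $f_i\ge s_i>k\delta$. If it is active, it removes at least the first $\delta$ units of the segment. This completes the induction, and taking $k=m$ proves the claim.

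Given $V$, the set $\{f_i=f_j\}$ has empty interior for all but countably many values of $s_i-s_j$. Hence, for each $\eta>0$ and with high probability when $m$ is large, the points covered by the claim are $\eta$-dense in $\{h_V<\ve-2\ve^2\}$. On the other hand, there are at most $N$ children, and they are tame as $m\to\infty$. So, if $\eta$ is small, with high probability every point of a child is within distance $\ve^2$ of the center of a ball of radius $2\eta$ contained in this child. This center must have height at least $\ve-2\ve^2$. \endproof

Perform a round in a disk of perimeter $1$, then in its children, and so on. In the $n$-th disk that is treated, use the parameters of Lemma \ref{round} with $p=2^{-n}\ve$. By Proposition \ref{record}, we can couple $X$ and $X^*$ so that all delays and records are the same. Holes, cells, and boundary points of holes are then in one-to-one correspondence. We discard the event, of probability at most $2\ve$, where the conclusion of Lemma \ref{round} fails somewhere. Let us list some properties that hold in both spaces.

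\smallskip
\emph{Heights.} A hole of generation $j$ lies in $\{h\ge j(\ve-3\ve^2)\}$, so the procedure terminates. A boundary point of color $i$ of a child of $V$ is within distance $\ve+\ve^2$, in $V$, of the left endpoint of $I_i$, which we call its \emph{parent}. Corresponding points have corresponding parents. In particular, the boundary of a hole of generation $j$ lies at height $j\ve+O(j\ve^2)$.

\emph{Cells are small.} The set reached by one color during a round has diameter at most $3\ve$. A component that is put into a cell in step 2 is bounded by the removed neighborhood and by at most one arc of a single color. Its interior is thus an open subset of $X\setminus\partial X$ whose frontier has diameter at most $6\ve$. Since $X$ is a topological disk, such sets have uniformly small diameter. So the maximal diameter of a cell tends to $0$ in probability as $\ve\to0$.

\emph{Chains of cells.} Following a point through the nested holes assigns a cell to it. If a rectifiable path joins two points of $X^*$, their cells are linked by a chain of cells met by the path, such that the counterparts in $X$ of consecutive cells intersect. This follows by induction on the number of removals. Either the path avoids the first cell, and stays in one hole. Or its parts before the first visit and after the last visit to this cell are paths in holes, ending on new boundaries. The counterparts of these endpoints lie in the first cell of $X$.

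\emph{Macroscopic holes.} Brownian holes of one generation have disjoint interiors, so by (B4) their perimeters satisfy
\begin{equation}\label{squares}
\E\Big[\sum z_V^2\Big]\le1.
\end{equation}
A hole of $X^*$ with inradius at least $\delta_0$ has volume at least the minimal volume of a ball of radius $\delta_0$. By \eqref{squares} and the integrability of the volume under $\P_1^*$, all such holes of a given generation have perimeter at least $\eta$, with high probability when $\eta$ is small, uniformly in $\ve$. So they are tame, as are their counterparts, and their number is tight.

\subsection{Proof of Proposition \ref{match}}

Let $\RR_\ve$ be the set of pairs $(x^*,x)$ such that $x$ lies in the counterpart of the cell of $x^*$. For each rational $r>0$, rank the holes of generation $\lfloor r/\ve\rfloor$ by decreasing inradius in $X^*$. By tightness and Skorokhod's theorem, along a sequence $\ve\to0$ we may assume that the following objects converge a.s.: the two disks, the closure of $\RR_\ve$, and all those ranked holes whose inradius does not vanish in the limit, with their counterparts and their $1$-Lipschitz maps into the two disks. We write $X^*,X,\RR$ for the limits. The relation $\RR$ projects onto both spaces and preserves heights.

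A hole is locally isometric to the ambient disk in its interior, and its boundary has almost constant height. Hence the interior of a limiting hole at level $r$ is mapped bijectively and locally isometrically onto a component of $\{h>r\}$, and the hole is the completion of this component. By (B3), in the Brownian disk the boundary of a limiting hole is mapped injectively.

\medskip\noindent
\emph{Step 1. The relation $\RR$ is the graph of a $1$-Lipschitz map $\pi$.}
Fix $x^*$, of height $H$, and let $F=\{x:(x^*,x)\in\RR\}$. Joining points near $x^*$ by short geodesics, and using chains of cells, we see that $F$ is connected.

Let $x\in F$. Successive parents give in the limit two geodesics to the boundary, $g^*$ from $x^*$ and $g$ from $x$. We parametrize them by height, and then $(g^*(r),g(r))\in\RR$ for all $r\le H$. For rational $r\in(0,H)$, the points $g^*(r)$ and $g(r)$ have the same parameter on the boundaries of the limiting hole containing $x^*$ and of its counterpart. So $g^*(r)$ determines $g(r)$. By (B2), $F$ is covered by three balls of radius $H-r$. Letting $r\uparrow H$, we find that the connected set $F$ is a single point $\pi(x^*)$. If $H=0$, the points $x^*$ and $x$ have the same boundary parameter, and the same conclusion holds.

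Thus $\pi$ is a continuous surjection and $\pi\circ\beta^*=\beta$. If $x^*$ has a unique geodesic to the boundary, we just saw that $\pi$ is isometric along it. By (B2) and continuity, $\pi$ is isometric along every geodesic to the boundary. By (B1), it is $1$-Lipschitz. In particular, $\varkappa\le1$ and $\HH(\partial X)=0$.

By \eqref{bdlaw}, it follows that $\pi$ preserves distances between boundary points. This argument applies along any subsequence, and also to the procedure continued inside a hole. Therefore, before passing to the limit, we have the following property for each $r\ge 0$ and $\delta_0>0$:
\begin{equation}\label{btob}
\sup|d_V-d_{V^*}|\longrightarrow0\quad\hbox{in probability as }\ve\to0.
\end{equation}
The supremum is over pairs of boundary parameters, and over holes of generation $\lfloor r/\ve\rfloor$ such that $V^*$ has inradius at least $\delta_0/2$.

\medskip\noindent
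\emph{Step 2. The bound $d^*\le3d$.}
We argue before the limit, and $o(1)$ refers to $\ve\to0$ for a fixed $\delta_0>0$. Let $(x^*,x)$ and $(y^*,y)$ belong to $\RR_\ve$. Let $m$ be a lowest point on a geodesic from $x$ to $y$. Let $\gamma$ follow this geodesic from $x$ to $m$, and then a geodesic from $m$ to $\partial X$. Let $j$, resp.\ $n$, be the largest integer $k$ such that $(k+1)\delta_0\le h(m)$, resp.\ $(k+1)\delta_0\le h(x)$, or $0$ if there is no such $k\geq 0$.

For $j\le k\le n$, let $V_k$ be the hole of generation $\lfloor k\delta_0/\ve\rfloor$ that contains the cell of $x$. Let $p_k$ be the point where $\gamma$ first hits $\partial V_k$, except that $p_0$ is the endpoint of $\gamma$. The part of $\gamma$ between $p_k$ and $p_{k-1}$ lies in $V_{k-1}$, and has length $\ell_k\ge\delta_0-o(1)$. Let $q$ be the ancestor of $p_k$ on $\partial V_{k-1}$. By \eqref{btob},
$$d^*(p_k^*,p_{k-1}^*)\le\delta_0+d_{V_{k-1}}(q,p_{k-1})+o(1)\le2\delta_0+\ell_k+o(1)\le3\ell_k+o(1).$$
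In the same way, $d^*(x^*,p_n^*)$ exceeds the length of $\gamma$ up to $p_n$ by at most $4\delta_0+o(1)$. Summing these bounds gives
$$d^*(x^*,p_j^*)\le3\,d(x,m)+10\,\delta_0+o(1).$$
The same holds for $y$, with the same point $p_j$. We let $\ve\to0$ and then $\delta_0\to0$. This proves the bound, and shows that $\pi$ is a bijection and that $\varkappa>0$.

\medskip\noindent
\emph{Step 3. Volumes.}
By scaling, $\E_z[\HH(X)]=\varkappa z^2$. We again argue before the limit, and consider only the generations $\lfloor k\delta_0/\ve\rfloor$, $k\ge0$. Let $S$ be the set of holes that are the first in their line of descent to have perimeter at most $\eta<1$.

A point of $X^*$ that is not covered by $S$ is within distance $3\delta_0$ of the boundary of a hole that contains it and has perimeter greater than $\eta$. By (B5) and \eqref{squares}, the expected volume of such points below height $M$ is at most $C(M/\delta_0+1)\delta_0^2/\eta+o(1)$. Hence $\E[\sum_Sz_V^2]\to1$ as $\ve\to0$ and then $\delta_0\to0$.

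Given the records that determine $S$, its holes are independent. The expected $\HH$-measure of the part of $X$ that they do not cover is $\varkappa(1-\E[\sum_Sz_V^2])$. Since the weights $z_V^2$ are at most $\eta^2$, the law of large numbers shows that
$$\HH(X)-\varkappa\sum_Sz_V^2\qquad\hbox{and}\qquad\HH(X^*)-\sum_Sz_V^2$$
are small in $L^1$ when $\eta$, then $\delta_0$, then $\ve$ are small. We add the measures $\HH$ to our list of converging objects, and we get $\HH(X)=\varkappa\HH(X^*)$ in the limit.

The same argument applies inside each macroscopic hole. So $\HH(\pi A)=\varkappa\HH(A)$ whenever $A$ is a component of $\{h^*>r\}$ with $r$ rational. Two such components are nested or disjoint. By (B5), every open subset of $X^*$ is, up to a null set, a disjoint union of such components. As $\pi$ preserves null sets, the identity extends to all Borel sets. This completes the proof for $z=1$, and the general case follows by scaling. \hfill$\square$

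\section{Identification of the metric}\label{sec:id}

In every matched pair, $\pi$ is an isometry between the boundaries, by \eqref{bdlaw}. By (B4), boundary length is therefore given by $\HH^\partial$ under $\P_z$ as well, for $z<\infty$.

\begin{lemma}\label{hered}
Let $(X,X^*,\pi)$ be a matched pair, and fix a boundary parameter $u$ and $t>0$. Almost surely, the balls $B(u,t)$ in $X$ and in $X^*$ have the same record, and $\pi(U_G^*)=U_G$ for every gap $G$. Given the record, $(\wh U_G,\wh U^*_G,\pi)$ is a matched pair.
\end{lemma}

\proof The gaps are the same since $\pi$ is an isometry between the boundaries. Let $U$ and $U^*$ be the components of a fixed boundary point, and let $Z$ and $Z^*$ be their perimeters, with value $0$ if the point is in the ball. By Proposition \ref{record}, $Z$ and $Z^*$ have the same law. Since $\pi$ is $1$-Lipschitz, $U\subset\pi(U^*)$. On the other hand, by (H3),
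$$\E[\HH(U)]=\varkappa\,\E[Z^2]=\varkappa\,\E[\HH(U^*)]=\E[\HH(\pi U^*)]<\infty.$$
So $\pi(U^*)\setminus U$ is a null set, and it has empty interior. The closed ball $B(u,t)$ is the closure of its interior. Hence the connected open set $\pi(U^*)$ does not meet this ball, and it equals $U$.

The bounds $d\le d^*\le3d$ pass to the intrinsic metrics and to the completions, and the relation between volumes is preserved. The extension of $\pi$ is $1$-Lipschitz, so it does not increase $\HH^\partial$ on the boundary. In particular $Z\le Z^*$, and thus $Z=Z^*$. It follows that $\pi$ preserves boundary length, hence the parametrizations. \endproof

\noindent{\it Proof of Theorem \ref{main}.} We already know that $\theta=1/2$. Let $(X,X^*,\pi)$ be a matched pair. Say that a disk $V$ is \emph{accessible} if it is obtained from $X$ by finitely many operations of the following kind: remove a ball with rational radius centered at a rational boundary parameter, and keep the component of one gap. There are countably many accessible disks. By Lemma \ref{hered} and induction, a.s.\ for each of them, $\pi$ is an isometry from the boundary of the corresponding Brownian disk $V^*$ onto the boundary of $V$.

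Let $x\ne y$ be interior points of $X$, and let $\eta>0$. Let $\gamma$ be a simple interior path from $x$ to $y$, of length at most $d(x,y)+\eta$. We claim that there is an accessible disk $V$ which contains $\gamma$ in its interior, and whose boundary is within distance $\eta$ of both $x$ and $y$.

Choose a point $x'\notin\gamma$ with $d(x,x')<\eta$, and a rectifiable path $P$ from $\partial X$ to $x'$ that avoids $\gamma$. Let $\rho>0$ be a small rational number. As long as $x'$ is in the interior of the current disk, consider the last point of $P$ that is not in this interior. It defines a boundary point of the current disk. We remove a ball of radius $\rho$ centered at a rational boundary parameter within distance $\rho/2$ of this point. If $\rho$ is small, this ball misses $\gamma$. Moreover, the components that are not associated with a gap have their frontier in this ball, so they are too small to contain $\gamma$. We may thus keep the component of $\gamma$. Each step advances by at least $\rho/2$ along $P$, so the process stops, and the boundary is then within distance $\eta$ of $x$. Repeating the operation for $y$ proves the claim.

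Let $p,q\in\partial V$ be within distance $\eta$ of $x,y$ in $V$. Then
$$d^*(\pi^{-1}x,\pi^{-1}y)\le6\eta+d_{V^*}(\pi^{-1}p,\pi^{-1}q)=6\eta+d_V(p,q)\le d(x,y)+9\eta.$$
Since $\eta$ is arbitrary, $\pi$ is an isometry. So $\P_z=\P^*_z$ for every $z<\infty$.

Finally, apply \eqref{abs1} to a bounded function $F$ of the ball of radius $t/3$. Let $z\to\infty$, avoiding a null set, and then let $l,r\to\infty$. This shows that $\E_\infty[F]$ is determined by the laws $\P_z$, $z<\infty$, through the same formula in both families. Since $t$ is arbitrary, $\P_\infty=\P^*_\infty$. \hfill$\square$

\end{document}
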